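\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\BBB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\dbar}{\bar d}
\DeclareMathOperator{\rk}{rk}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\begin{document}
\title[Intrinsic ergodicity in every dimension]{Intrinsic ergodicity in every dimension: exchange shifts, random-cluster models, and sandpiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

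\begin{abstract}
We show that a combinatorial condition on the language of a $\ZZ^d$ shift space, the exchange property, forces a unique measure of maximal entropy, and that this measure is Bernoulli. Unlike specification, the condition works in every dimension. It passes to additive factors, and a weighted version gives unique equilibrium states. As applications, we prove that the random-cluster model with $q<1$ and the arboreal gas have exactly one translation-invariant Gibbs measure at every parameter value. We also prove that the abelian sandpile shift is intrinsically ergodic, which settles a question left open by Schmidt and Verbitskiy. The main tool is a transportation inequality that applies, in particular, to the uniform measure on the lattice points of a polymatroid.
\end{abstract}
\maketitle

\section{Introduction}

A shift space is \emph{intrinsically ergodic} when it carries exactly one measure of maximal entropy (\emph{mme}). For $\ZZ$-actions, the usual way to read this off from the language is through a gluing condition. Bowen \cite{Bow} proved that specification suffices. Climenhaga and Thompson \cite{CT} showed that one need only glue a large enough collection of words, and obtained in this way a class of intrinsically ergodic shifts that is closed under subshift factors. Their method has since been taken much further; see \cite{Cl1,Cl2,CT2,Pav}.

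For $\ZZ^d$-actions with $d\ge2$, gluing is not enough, as Burton and Steif \cite{BS} showed. A simple example is the Widom--Rowlinson shift on the symbols $-M,\dots,M$, in which neighbouring symbols may not have opposite signs. Any two distant patterns can be glued by filling in with zeros. The shift is even a factor of a full shift: replace both symbols of each forbidden pair by $0$. Nevertheless it has more than one mme when $M$ is large \cite{LG}. Uniqueness in higher dimensions has mostly been proved by perturbative estimates, by monotonicity, or by methods special to one model, as for spanning forests \cite{BP,Sh}. This leaves the following problem.

\begin{problem}
Find a combinatorial property of the language that implies intrinsic ergodicity in every dimension and is inherited by a natural class of factors.
\end{problem}

Our answer is modelled on the exchange axiom for matroids. Think of a pattern as placing a bounded number of chips at each site. The shift has the \emph{exchange property} if the following holds for any two legal patterns $u,v$ on a cube. Wherever $u$ has more chips than $v$, one chip can be passed from $u$ to $v$ so that both patterns stay legal, provided we may also pass one chip back at some site where $v$ has more. An \emph{additive factor} is obtained by discarding some sites and pooling the chips in groups of the others. Precise definitions are in \S\ref{sec:results}.

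\begin{thma}\label{thm:A}
Let $d\ge1$. Every $\ZZ^d$ shift space with the exchange property is intrinsically ergodic, and so is each of its additive factors. In each case the unique mme is Bernoulli.
\end{thma}

There is no smallness, finite type, or positive correlation hypothesis. Some restriction on the factor maps is unavoidable, since full shifts have the exchange property and factor onto the Widom--Rowlinson shift.

Theorem~\ref{thm:A} is a case of a result on equilibrium states (Theorem~\ref{thm:main}), which also applies to the random-cluster model with cluster weight $q<1$. Here the FKG inequality fails, and with it the usual theory of the infinite-volume limit \cite{Gr}. The same is true of the arboreal gas, or weighted random forest, which has a percolation transition when $d\ge3$ \cite{BCH}; its Gibbs measures are studied in \cite{HH}. To our knowledge, uniqueness for these models was known only in restricted ranges of the parameters.

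\begin{thma}\label{thm:B}
Let $d\ge2$, $0<p<1$ and $0<q\le1$. The random-cluster model on $\ZZ^d$ has exactly one translation-invariant Gibbs measure. This measure is Bernoulli, depends continuously on $(p,q)$, and is the weak* limit of the random-cluster measures on the tori $(\ZZ/n\ZZ)^d$. The corresponding statements hold for the arboreal gas at every activity $\beta>0$.
\end{thma}

In particular, neither model has a first-order phase transition. We do not rule out Gibbs measures that are not translation-invariant.

Our last application is the shift of recurrent configurations of the abelian sandpile. Like a $\beta$-shift, it consists of digit expansions defined by an infinite list of inequalities. Schmidt and Verbitskiy \cite{SV} proved intrinsic ergodicity for the dissipative sandpile and left open the critical case, which is the standard model.

\begin{thma}\label{thm:C}
For every $d\ge2$, the critical abelian sandpile shift on $\ZZ^d$ is intrinsically ergodic.
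\end{thma}

All three theorems rest on an inequality in finite volume (Theorem~\ref{thm:transport}). It says that a measure with the exchange property cannot be moved a macroscopic distance at a small cost in entropy. To prove it, we replace each digit $k$ by a Gamma variable of shape $k+1$. By a theorem of Br\"and\'en and Huh \cite{BH}, the resulting density is log-concave. Two distinct phases would then have a midpoint of too large a volume. Finally, we remove the smoothing by observing the digits repeatedly.

We compare this with earlier work. That concentration of measure leads to uniqueness and to the Bernoulli property is a known principle; see Marton and Shields \cite{MS} and Chazottes, Moles, Redig and Ugalde \cite{CMRU}, and Austin \cite{Au} for recent related work. For digits in $\{0,1\}$, Theorem~\ref{thm:transport} can be derived from the concentration inequality of Cryan, Guo and Mousa \cite{CGM}, which builds on \cite{ALOV,BH}. For spanning trees it follows from Pemantle and Peres \cite{PP}. Those inequalities could therefore be used in the proofs of Theorems~\ref{thm:B} and~\ref{thm:C}, although we have not found these consequences in the literature. For larger digits, the inequality of \cite{CGM} concerns measures with factorial weights, and does not cover the uniform measures that govern maximal entropy. This case is needed for additive factors, and appears to be new.

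Several ingredients of the proof have precedents. Barvinok \cite{Ba} used the same Gamma integral to count contingency tables. Our use of the Knothe map is close to Klartag's \cite{Kl}, and repeated observation is in the spirit of the localisation argument of Eldan and Shamir \cite{ES}. The sandpile argument uses the minimal configurations of J\'arai and Werning \cite{JW}.

Section~\ref{sec:results} contains the definitions and the general results. Theorem~\ref{thm:B} is deduced in \S\ref{sec:rc} and Theorem~\ref{thm:C} in \S\ref{sec:sand}. The general results are proved in \S\S\ref{sec:proof}--\ref{sec:other}.

\section{Definitions and statement of results}\label{sec:results}

\subsection{Languages and measures}
Fix a finite set $S$ and an integer $m\ge1$. We call $\ZZ^d\times S$ the set of \emph{sites}. A \emph{shift space} is a closed subset $X$ of $\{0,\dots,m\}^{\ZZ^d\times S}$ that is invariant under all translations $\sigma^z$, $z\in\ZZ^d$. Put
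\[
\Lambda_n=\{1,\dots,n\}^d,\qquad E_n=\Lambda_n\times S.
\]
Let $\LLL_n$ be the set of restrictions to $E_n$ of points of $X$, and write $\nu|_n$ for the marginal of a measure $\nu$ on $E_n$. The Shannon entropy of an invariant measure satisfies $H(\nu|_n)\ge n^dh(\nu)$.

For continuous $\ph\colon X\to\mathbb R$, let $\Phi_n=\sum_{z\in\Lambda_n}\ph\circ\sigma^z$. The variational principle \cite{Mi} states that
\begin{equation}\label{eq:vp}
P(\ph):=\lim_{n\to\infty}n^{-d}\log\sum_{u\in\LLL_n}\sup_{[u]}e^{\Phi_n}
=\sup_\nu\Big(h(\nu)+\int\ph\,d\nu\Big).
\end{equation}
The supremum is attained because entropy is upper semicontinuous. The maximisers are the \emph{equilibrium states}, and for $\ph=0$ they are the mmes. An invariant measure is \emph{Bernoulli} if it is isomorphic to an i.i.d.\ field; we allow the trivial one.

Let $I$ be a finite set and let $\mu,\nu$ be probability measures on $\{0,\dots,m\}^I$. We write $D(\nu\|\mu)=\int\log(d\nu/d\mu)\,d\nu$ for relative entropy, and
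\[
\dbar(\nu,\mu)=\min\frac1{\#I}\sum_{i\in I}\PP(x_i\ne y_i),
\]
where the minimum is over all couplings of $x\sim\mu$ and $y\sim\nu$.

\subsection{Exchange properties}
Let $e_i$, $i\in I$, be the unit vectors of $\ZZ^I$. Functions on $\{0,\dots,m\}^I$ are extended to $\ZZ^I$ by zero.

\begin{definition}\label{def:ex}
A non-zero function $W\colon\{0,\dots,m\}^I\to[0,\infty)$ is an \emph{exchange weight} if, whenever $W(u)W(v)>0$ and $u_i>v_i$, we have
\[
W(u-w)\,W(v+w)\ge W(u)\,W(v)
\]
either for $w=e_i$, or for $w=e_i-e_j$ with some $j$ such that $u_j<v_j$. A set has the \emph{exchange property} if its indicator is an exchange weight. A shift space has the exchange property if every $\LLL_n$ does.
\end{definition}

In the terminology of Murota \cite{Mu}, the condition says that $\log W$ is $\mathrm M^\natural$-concave. The first two facts below are immediate from the definition. The others are standard \cite[Chapters 4 and 6]{Mu}.

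\begin{enumerate}[(E1)]
\item A product of exchange weights in disjoint sets of variables is an exchange weight.
\item An exchange weight remains one when multiplied by $\prod_ig_i(u_i)$, where each $g_i$ is a positive log-concave sequence.
\item The exchange property of a set survives deleting a coordinate, and replacing two coordinates by their sum.
\item The bases of a matroid have the exchange property. So do its independent sets, and more generally the integer points of an integral polymatroid.
\end{enumerate}

\begin{definition}\label{def:pot}
A continuous function $\ph$ on a shift space $X$ is an \emph{exchange potential} if there are exchange weights $W_n$ with support $\LLL_n$ such that
\[
\sup_{x\in X}\big|\log W_n(x|_{E_n})-\Phi_n(x)\big|=o(n^d).
\]
We write $Z_n=\sum_uW_n(u)$ and $\mu_n=W_n/Z_n$.
\end{definition}

If $X$ has the exchange property, then $\ph=0$ is an exchange potential, and $\mu_n$ is the uniform measure on $\LLL_n$.

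Let $S_0\subset S$, let $S'$ be finite, and let $\pi\colon\ZZ^d\times S_0\to\ZZ^d\times S'$ commute with translations. The formula $y_j=\sum_{\pi(i)=j}x_i$ defines a sliding block code. The image of $X$ under such a code is an \emph{additive factor} of $X$.

\subsection{Statement of results}

\begin{thma}\label{thm:main}
Let $\ph$ be an exchange potential on a $\ZZ^d$ shift space $X$. Then $\ph$ has a unique equilibrium state $\mu$, and $\mu$ is Bernoulli. Moreover, if $\nu_n$ are probability measures on $\LLL_n$ with $D(\nu_n\|\mu_n)=o(n^d)$, then $\dbar(\nu_n,\mu|_n)\to0$.
\end{thma}

Taking $\nu_n=\mu_n$ identifies $\mu$ as the limiting distribution of the weighted patterns. The theorem is a consequence of the following estimate, whose constants do not depend on the number of sites or on the weight.

\begin{thma}\label{thm:transport}
For every $m\ge1$ and $\eps>0$ there is $\delta>0$ with the following property. If $I$ is finite, $\mu$ and $\nu$ are probability measures on $\{0,\dots,m\}^I$, and $\mu$ is an exchange weight, then
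\[
D(\nu\|\mu)\le\delta\,\#I\quad\Longrightarrow\quad\dbar(\nu,\mu)\le\eps.
\]
\end{thma}

\begin{proposition}\label{prop:factor}
The exchange property passes to additive factors.
\end{proposition}

Theorem~\ref{thm:A} follows from Proposition~\ref{prop:factor} and Theorem~\ref{thm:main} with $\ph=0$.

\begin{remark}
One cannot allow all local potentials in Theorem~\ref{thm:main}, as the Ising model shows. Nor can one allow all $q$ in Theorem~\ref{thm:B}, since the transition is of first order for large $q$ \cite{Gr}.
\end{remark}

\section{Application to polymatroid shifts and random-cluster models}\label{sec:rc}

\subsection{Polymatroid shifts}
Let $f$ be a translation-invariant, non-decreasing, integer-valued function on finite sets of sites, with $f(\emptyset)=0$ and
\[
f(F\cup F')+f(F\cap F')\le f(F)+f(F').
\]
Let $X_f$ consist of the non-negative integer configurations such that $\sum_{i\in F}x_i\le f(F)$ for every finite $F$. A pattern on $E_n$ that satisfies these inequalities can be extended by zeros. Hence $\LLL_n$ is the set of integer points of a polymatroid, and Theorem~\ref{thm:A} applies by (E4).

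This covers the shift of forests in $\ZZ^d$, the shift of subgraphs that are unions of $k$ forests, and the shift of independent sets of any translation-invariant finitary matroid on the sites.

For an example of an additive factor, record an orientation of $\ZZ^d$ by putting one chip on the head of each edge, with one site for each half-edge. This shift has the exchange property by (E1). Pooling the chips at each vertex shows that the sofic shift of in-degree sequences is intrinsically ergodic.

\subsection{Random-cluster models and the arboreal gas}
Take $m=1$ and $S=\{1,\dots,d\}$, and identify the sites with the edges of $\ZZ^d$. Let $V_n$ be the set of endpoints of edges in $E_n$. Let $\partial V_n$ consist of those that also meet an edge outside $E_n$, so that $\#\partial V_n=O(n^{d-1})$. For $\omega\subset E_n$, let $\rk\omega$ be $\#V_n$ minus the number of components of $(V_n,\omega)$. This is the rank function of a matroid.

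With $\beta=p/(1-p)$, the free random-cluster measure $\mu_n$ is proportional to
\[
W_n(\omega)=\beta^{\#\omega}q^{-\rk\omega}.
\]
For the arboreal gas, $W_n(\omega)=\beta^{\#\omega}$ if $\omega$ is a forest, and $W_n(\omega)=0$ otherwise.

A \emph{boundary condition} is a partition $\xi$ of $\partial V_n$. The measure $\mu_n^\xi$ is defined by the same formulas after identifying the vertices in each class of $\xi$. We call an invariant measure $\nu$ \emph{Gibbs} if each $\nu|_n$ is a convex combination of the $\mu_n^\xi$. This includes the invariant measures that satisfy the DLR equations, under either convention for connections at infinity. It also includes the invariant limits of finite-volume measures.

\begin{lemma}\label{lem:rank}
If $\rk$ is the rank function of a finite matroid and $0<q\le1$, then $q^{-\rk}$ is an exchange weight.
\end{lemma}

This is known; a short proof is included in \S\ref{sec:other}.

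\begin{proof}[Proof of Theorem~\ref{thm:B}]
In both models $W_n$ is an exchange weight, by Lemma~\ref{lem:rank}, (E2) and (E4). For the arboreal gas, take $X$ to be the shift of forests and $\ph(\omega)=(\log\beta)\sum_s\omega_{(0,s)}$. For the random-cluster model, take the full shift and
\[
\ph(\omega)=(\log\beta)\sum_s\omega_{(0,s)}-(\log q)\Big(1-\frac1{\#C_0(\omega)}\Big),
\]
where $C_v(\omega)$ is the cluster of $v$. The function $1/\#C_0$ is continuous, since it is either determined by the nearby edges or small. The sum $\sum_{v\in\Lambda_n}1/\#C_v$ counts each cluster that lies in $V_n\setminus\partial V_n$ exactly once. The other clusters contribute at most $\#\partial V_n$ in total. Thus $\log W_n=\Phi_n+O(n^{d-1})$, and $\ph$ is an exchange potential. Let $\mu$ be its equilibrium state.

We claim that there is a constant $C$ such that
\begin{equation}\label{eq:bc}
\mu_n^\xi\le e^{Cn^{d-1}}\mu_n\quad\text{for all }n\text{ and }\xi.
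\end{equation}
For the random-cluster model this holds because the identifications change the rank by at most $\#\partial V_n$. For the arboreal gas, $\mu_n^\xi$ is $\mu_n$ conditioned on an event that contains every forest with no edge meeting $\partial V_n$. Deleting all edges that meet $\partial V_n$ shows that this event has probability at least $(1+\beta)^{-2d\,\#\partial V_n}$.

By \eqref{eq:bc}, an invariant Gibbs measure $\nu$ has $D(\nu|_n\|\mu_n)=O(n^{d-1})$. Theorem~\ref{thm:main} gives $\dbar(\nu|_n,\mu|_n)\to0$, and so $\nu=\mu$ by Lemma~\ref{lem:dbar} below.

On a large torus, the conditional law on $E_n$ given the other edges is some $\mu_n^\xi$. Every limit point of the torus measures is therefore an invariant Gibbs measure. This proves existence, and also convergence to $\mu$. Finally, each $\mu_n^\xi$ depends continuously on the parameters. So a limit of invariant Gibbs measures along a convergent sequence of parameters is Gibbs, and continuity follows from uniqueness.
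\end{proof}

\section{Application to sandpiles}\label{sec:sand}

\subsection{The sandpile shift}
Let $d\ge2$, and write $\deg_F(v)$ for the number of neighbours of $v$ in $F$. A pattern $x$ with values in $\{0,\dots,2d-1\}$ is \emph{allowed} if every finite non-empty subset $F$ of its domain contains a vertex $v$ with $x_v\ge\deg_F(v)$. The \emph{sandpile shift} $\RRR$ is the set of allowed configurations on $\ZZ^d$.

Similarly, let $\Gamma$ be a finite multigraph with a root. An integer function on the other vertices is \emph{recurrent} if $0\le x_v<\deg_\Gamma(v)$ and the same condition holds for all sets $F$ of non-root vertices. An equivalent form of the condition is that there is a \emph{burning order}: an ordering of the non-root vertices in which each $v$ has at most $x_v$ later neighbours.

For a cube $\Lambda$, let $\Gamma_\Lambda$ be obtained from $\ZZ^d$ by collapsing the complement of $\Lambda$ to a root. An allowed pattern on $\Lambda$ extends to a point of $\RRR$ if we put $2d-1$ everywhere outside. So the patterns of $\RRR$ on $\Lambda$ are exactly the recurrent functions on $\Gamma_\Lambda$.

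We use three known results.
\begin{enumerate}[(S1)]
\item The number of recurrent functions on $\Gamma$ equals the number $\tau(\Gamma)$ of spanning trees \cite{Dh}.
\item As $\Lambda$ exhausts $\ZZ^d$, the uniform spanning tree of $\Gamma_\Lambda$ converges to a random forest, the wired spanning forest. Almost surely each of its components is infinite and has one end \cite{BLPS}.
\item Let $\nu$ be an mme of a $\ZZ^d$ shift space $X$, and let $u,u'$ be patterns with the same finite domain. If replacing $u$ by $u'$ in a point of $X$ always gives a point of $X$, then $\nu[u]\le\nu[u']$ \cite{GRP}.
\end{enumerate}

\subsection{Tight patterns}
An allowed pattern $\xi$ on a finite set $U$ is \emph{tight} if $\sum_{v\in U}\xi_v$ equals the number of edges with both ends in $U$. Every $U$ carries a tight pattern: let $\xi_v$ count the lexicographically later neighbours of $v$ in $U$.

\begin{lemma}\label{lem:tight}
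Let $\xi$ be tight on $U\subset\Lambda$. Every recurrent function on $\Gamma_\Lambda$ that extends $\xi$ has a burning order in which $U$ comes last. It remains recurrent when $\xi$ is replaced by any allowed pattern on $U$. The number of such extensions is $\tau(\Gamma_\Lambda-U)$.
\end{lemma}

\begin{proof}
Take a burning order and sum its defining inequalities over $U$. The edges inside $U$ already account for all of $\sum_U\xi_v$, so no vertex of $U$ has a later neighbour outside $U$. We may therefore move $U$ to the end of the order. After that, $\xi$ can be replaced by any allowed pattern, with $U$ reordered accordingly. It also follows that an extension $x$ of $\xi$ is recurrent if and only if $v\mapsto x_v-\deg_U(v)$ is recurrent on $\Gamma_\Lambda-U$. Now apply (S1).
\end{proof}

Let $U$ be finite and connected, and let $E(U)$ be the set of edges that meet $U$. Let $\eta\subset E(U)$ consist of a spanning tree of $U$ and one edge leaving $U$. There are $\tau(\Gamma_\Lambda-U)$ spanning trees $T$ of $\Gamma_\Lambda$ with $T\cap E(U)=\eta$. By (S2), the limit
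\[
a_U=\lim_{\Lambda\uparrow\ZZ^d}\frac{\tau(\Gamma_\Lambda-U)}{\tau(\Gamma_\Lambda)}
\]
exists.

\begin{lemma}\label{lem:tightmeasure}
If $\nu$ is an mme of $\RRR$ and $\xi$ is tight on $U$, then $\nu[\xi]=a_U$.
\end{lemma}

\begin{proof}
Fix $L$ so large that the sets $U+z$, $z\in L\ZZ^d$, are pairwise disjoint and non-adjacent. Let $I_n$ be the set of these $z$ with $U+z\subset\Lambda_n$. For $z\in I_n$, define two indicators. The first, $A_z(x)$, records whether a recurrent function $x$ shows $\xi$ on $U+z$. The second, $B_z(T)$, records whether a spanning tree $T$ of $\Gamma_{\Lambda_n}$ satisfies $T\cap E(U+z)=\eta+z$.

Let $J\subset I_n$ and $U_J=\bigcup_{z\in J}(U+z)$. The copies of $\xi$ form a tight pattern on $U_J$, so Lemma~\ref{lem:tight} gives
\[
\#\{x:A_z(x)=1\ \forall z\in J\}=\tau(\Gamma_{\Lambda_n}-U_J)=\#\{T:B_z(T)=1\ \forall z\in J\}.
\]
By inclusion--exclusion, the families $(A_z)$ and $(B_z)$ have the same law when $x$ and $T$ are uniform.

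The relative entropy of $\nu|_n$ with respect to the uniform measure is $\log\#\LLL_n-H(\nu|_n)$, which is $o(n^d)$ because $\nu$ is an mme. Choose a random tree $T'$ as follows: give $(B_z)$ the law that $(A_z)$ has under $\nu$, and let $T'$ be uniform given these values. Relative entropy does not increase under maps, so $T'$ has relative entropy $o(n^d)$ with respect to the uniform tree $T$.

By (E4) and Theorem~\ref{thm:transport}, we can couple $T'$ and $T$ so that they differ in $o(n^d)$ edges on average. Each edge affects at most one $B_z$. Hence
\[
\#I_n\cdot\nu[\xi]=\EE\sum_zB_z(T')=\EE\sum_zB_z(T)+o(n^d)=\#I_n\cdot a_U+o(n^d).
\]
In the last step we used that most $z$ are far from the boundary. Since $\#I_n$ has order $n^d$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
Fix a cube $Q$. For finite connected $U\supset Q$, let $\BBB_U$ be the set of allowed patterns $\zeta$ on $U$ such that $\zeta_v<\deg_U(v)$ for all $v\in U\setminus Q$. Form a graph $\Gamma'_U$ by collapsing the complement of $U$ to a root and deleting the edges from $U\setminus Q$ to the root. Then $\BBB_U$ is the set of recurrent functions on $\Gamma'_U$, and so $\#\BBB_U=\tau(\Gamma'_U)$.

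Orient a spanning tree $T$ of $\Gamma_\Lambda$ towards the root, or a one-ended forest $T$ towards its ends. Consider the set of vertices whose forward path meets $Q$, including $Q$ itself. This set equals $U$ if and only if $T\cap E(U)$ is a spanning tree of $\Gamma'_U$. Indeed, in both cases $T\cap E(U)$ consists exactly of the edges pointing out of vertices of $U$, and those that leave $U$ start in $Q$. This event depends on finitely many edges, and it holds for $\tau(\Gamma'_U)\,\tau(\Gamma_\Lambda-U)$ spanning trees of $\Gamma_\Lambda$. In the wired spanning forest the set is finite almost surely, by (S2). Therefore
\begin{equation}\label{eq:sum}
\sum_U a_U\,\#\BBB_U=1.
\end{equation}

Let $\nu$ be an mme, and choose a tight pattern $\xi_U$ on each $U$. For $\zeta\in\BBB_U$, let $Y_{U,\zeta}$ be the set of configurations obtained from points of $\RRR\cap[\xi_U]$ by replacing $\xi_U$ with $\zeta$. By Lemma~\ref{lem:tight}, $Y_{U,\zeta}\subset\RRR$.

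Given a cube $\Lambda\supset U$, apply (S3) to each allowed pattern on $\Lambda$ that extends $\xi_U$ and to its modification. Summing over these patterns and letting $\Lambda$ grow, we obtain
\begin{equation}\label{eq:Y}
\nu(Y_{U,\zeta})\ge\nu[\xi_U]=a_U.
\end{equation}

The sets $Y_{U,\zeta}$ are pairwise disjoint. To see this, let $x\in Y_{U,\zeta}$. We claim that $U$ is the largest finite set $F\supset Q$ such that $x_v<\deg_F(v)$ for all $v\in F\setminus Q$. The set $U$ has this property by definition. If $F\not\subset U$, take a cube containing $F\cup U$ and a burning order in which $U$ comes last. The first vertex $v$ of $F$ then lies outside $U$ and satisfies $x_v\ge\deg_F(v)$. This proves the claim, so $x$ determines both $U$ and $\zeta$.

By \eqref{eq:sum}, equality holds in \eqref{eq:Y} and the sets $Y_{U,\zeta}$ cover almost all of $\RRR$. For every pattern $w$ on $Q$ we conclude that
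\[
\nu[w]=\sum_Ua_U\,\#\{\zeta\in\BBB_U:\zeta|_Q=w\}.
\]
The right-hand side does not depend on $\nu$, and $Q$ was arbitrary. \qed

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:transport}}\label{sec:proof}

\subsection{A log-concave smoothing}
Until \S\ref{sec:unique}, we take $I=\{1,\dots,N\}$. Let $\gamma_k(t)=t^ke^{-t}/k!$, a probability density on $(0,\infty)$. An \emph{observation} of $x\in\{0,\dots,m\}^N$ is a random vector $t$ whose coordinates are independent with densities $\gamma_{x_i}$. If $x\sim\mu$, then $t$ has the smooth positive density
\[
\hat\mu(t)=e^{-\sum_it_i}\sum_x\mu(x)\frac{t^x}{x!},
\qquad\text{where }\frac{t^x}{x!}=\prod_i\frac{t_i^{x_i}}{x_i!}.
\]
The conditional law of $x$ given $t$ is
\begin{equation}\label{eq:post}
\mu_t(x)\propto\mu(x)\,t^x/x!.
\end{equation}
If $\mu$ is an exchange weight, then so is $\mu_t$, by (E2).

We need the following result of Br\"and\'en and Huh \cite[Theorems 2.30 and 3.14]{BH}.

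\begin{theorem}\label{thm:BH}
Let $V$ be a non-zero, non-negative function on the non-negative integer vectors of a given length and a given sum. Suppose that whenever $V(u)V(v)>0$ and $u_i>v_i$, there is $j$ with $u_j<v_j$ and
\[
V(u-e_i+e_j)\,V(v+e_i-e_j)\ge V(u)\,V(v).
\]
Then $\sum_uV(u)\,t^u/u!$ is log-concave on the positive orthant.
\end{theorem}

\begin{lemma}\label{lem:lc}
If $\mu$ is an exchange weight, then $\hat\mu$ is log-concave.
\end{lemma}

\begin{proof}
Write $|x|=\sum_ix_i$. For $K\ge mN$, add a coordinate and put $V(K-|x|,x)=\mu(x)$. Definition~\ref{def:ex} is equivalent to the hypothesis of Theorem~\ref{thm:BH} for $V$ \cite[Theorem 6.2]{Mu}. Set the extra variable of the polynomial equal to $K$ and multiply by $K!/K^K$. This shows that
\[
t\mapsto\sum_x\frac{K!}{(K-|x|)!\,K^{|x|}}\,\mu(x)\frac{t^x}{x!}
\]
is log-concave. The first factor in each term tends to $1$ as $K\to\infty$.
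\end{proof}

\subsection{Coupling two observations}
For a probability vector $a$ on $\{0,\dots,m\}$, let $g_a=\sum_ka_k\gamma_k$, and let $R_a\colon(0,1)\to(0,\infty)$ be the inverse of its distribution function. Put
\[
\kappa(J)=\log\frac{1+J}{2\sqrt J}.
\]
This function is non-negative on $(0,\infty)$ and vanishes only at $J=1$. Define
\[
\rho(a,b)=\int_0^1\big|\log R_a-\log R_b\big|\,du,
\qquad
c(a,b)=\int_0^1\kappa\big(R_b'/R_a'\big)\,du.
\]

\begin{lemma}\label{lem:1d}
For every $\eps>0$ there is $C_\eps$, depending only on $\eps$ and $m$, such that $\rho\le\eps+C_\eps c$.
\end{lemma}

\begin{proof}
For fixed $u$, both $R_a(u)$ and $R_a'(u)=1/g_a(R_a(u))$ depend continuously on $a$. Moreover, $R_a$ lies between the quantile functions of $\gamma_0$ and $\gamma_m$, whose logarithms are integrable. So $\rho$ is bounded and continuous, and $c$ is lower semicontinuous by Fatou's lemma.

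If $c(a,b)=0$, then $R_a'=R_b'$. Since $R_a(0+)=R_b(0+)=0$, this gives $R_a=R_b$ and $\rho(a,b)=0$. Hence $c$ is bounded away from zero on the compact set $\{\rho\ge\eps\}$, which proves the lemma.
\end{proof}

Let $\theta(y)=\inf_{\eps>0}(\eps+C_\eps y)$. This function is concave and non-decreasing, and $\theta(y)\to0$ as $y\to0$. For $s,t\in(0,\infty)^N$, put
\[
\ell(s,t)=\frac1N\sum_i|\log s_i-\log t_i|.
\]

\begin{lemma}\label{lem:knothe}
Let $\mu$ be an exchange weight and let $D(\nu\|\mu)<\infty$. There is a coupling of $t\sim\hat\mu$ and $s\sim\hat\nu$, depending measurably on $(\mu,\nu)$, such that
\[
\EE\,\ell(s,t)\le\theta\big(D(\nu\|\mu)/N\big).
\]
\end{lemma}

\begin{proof}
Under $\hat\mu$, the conditional density of $t_i$ given $t_1,\dots,t_{i-1}$ is $g_{a_i}$, where $a_i$ is the conditional law of the $i$th digit. Define $b_i$ in the same way from $\nu$ and $s_1,\dots,s_{i-1}$. Take independent uniform variables $u_i$, and set successively
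\[
t_i=R_{a_i}(u_i),\qquad s_i=R_{b_i}(u_i).
\]
This is the Knothe coupling. It makes $s$ a smooth function of $t$, in which $s_i$ depends only on $t_1,\dots,t_i$. Moreover,
\[
J_i:=\frac{\partial s_i}{\partial t_i}=\frac{R'_{b_i}(u_i)}{R'_{a_i}(u_i)}>0,
\qquad
\hat\mu(t)=\hat\nu(s)\prod_iJ_i.
\]

The map $t\mapsto(t+s)/2$ is triangular, and its $i$th coordinate increases with $t_i$. So it is injective, with Jacobian $\prod_i(1+J_i)/2$. Changing variables and using Lemma~\ref{lem:lc}, we get
\begin{align*}
1&\ge\int\hat\mu\Big(\frac{t+s}2\Big)\prod_i\frac{1+J_i}2\,dt
\ge\int\sqrt{\hat\mu(t)\hat\mu(s)}\,\prod_i\frac{1+J_i}2\,dt\\
&=\EE\bigg[\sqrt{\frac{\hat\mu(s)}{\hat\nu(s)}}\;\prod_i\frac{1+J_i}{2\sqrt{J_i}}\bigg].
\end{align*}
Take logarithms and apply Jensen's inequality. As $u_i$ is independent of $(a_i,b_i)$, this yields
\[
\sum_i\EE\,c(a_i,b_i)=\sum_i\EE\,\kappa(J_i)\le\tfrac12D(\hat\nu\|\hat\mu)\le D(\nu\|\mu).
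\]
Finally, $\EE|\log s_i-\log t_i|=\EE\,\rho(a_i,b_i)$, so Lemma~\ref{lem:1d} gives the result.
\end{proof}

\subsection{Removing the smoothing}
We now prove Theorem~\ref{thm:transport}. Suppose $D(\nu\|\mu)\le\delta N$, and put $\mu^0=\mu$ and $\nu^0=\nu$. Given $\mu^j$ and $\nu^j$, draw $(s^{j+1},t^{j+1})$ from the coupling of Lemma~\ref{lem:knothe} for this pair, and let
\[
\mu^{j+1}=(\mu^j)_{t^{j+1}},\qquad\nu^{j+1}=(\nu^j)_{s^{j+1}}.
\]
Each $\mu^j$ is an exchange weight, and the supports do not change, so the process can be continued. Write
\[
D_j=\frac1N\EE\,D(\nu^j\|\mu^j),\qquad\ell_j=\EE\,\ell(s^j,t^j).
\]

By \eqref{eq:post}, we have $|\log(\mu_s/\mu_t)|\le2mN\ell(s,t)$ on the support of $\mu$. Hence
\[
D(\nu_s\|\mu_t)\le D(\nu_s\|\mu_s)+2mN\ell(s,t).
\]
The chain rule for relative entropy gives $\EE\,D(\nu_s\|\mu_s)\le D(\nu\|\mu)$ when $s\sim\hat\nu$. Apply these two facts to $(\mu^j,\nu^j)$, and use Lemma~\ref{lem:knothe} and the concavity of $\theta$. We obtain
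\begin{equation}\label{eq:rec}
D_0\le\delta,\qquad\ell_{j+1}\le\theta(D_j),\qquad D_{j+1}\le D_j+2m\,\theta(D_j).
\end{equation}

Stop after $r$ steps and draw $x\sim\mu^r$ and $y\sim\nu^r$. By Bayes' rule, $x$ has law $\mu$, and $t^1,\dots,t^r$ are conditionally independent observations of $x$. The same holds for $y$, $\nu$ and $s^1,\dots,s^r$.

Under the density $\gamma_k$, the variable $\log t$ has variance at most $\pi^2/6<2$. Its mean $\psi_k$ satisfies $\psi_{k+1}-\psi_k=1/(k+1)$. Thus $|\psi_{x_i}-\psi_{y_i}|\ge1/m$ whenever $x_i\ne y_i$. Also
\[
\EE\Big|\psi_{x_i}-\frac1r\sum_{j=1}^r\log t_i^j\Big|\le\sqrt{2/r},
\]
and likewise for $y_i$. The triangle inequality now gives
\[
\dbar(\nu,\mu)\le m\Big(2\sqrt{2/r}+\frac1r\sum_{j=1}^r\ell_j\Big).
\]
Choose $r$ so that $2m\sqrt{2/r}\le\eps/2$. By \eqref{eq:rec}, we can then choose $\delta$, depending only on $m$ and $\eps$, so that $\ell_j\le\eps/2m$ for all $j\le r$. This proves Theorem~\ref{thm:transport}. \qed

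\subsection{Uniqueness of the equilibrium state}\label{sec:unique}

\begin{lemma}\label{lem:dbar}
If $\nu,\nu'$ are invariant and $\dbar(\nu|_n,\nu'|_n)\to0$, then $\nu=\nu'$.
\end{lemma}

\begin{proof}
Consider a cylinder that depends on $k$ sites, and count its translates inside $E_n$ that contain a given pattern. Changing one digit changes the count by at most $k$. There are $n^d(1-o(1))$ translates in all. Taking expectations under an optimal coupling shows that $\nu$ and $\nu'$ give the cylinder the same measure.
\end{proof}

Let $\ph$ be an exchange potential. By \eqref{eq:vp}, $\log Z_n=n^dP(\ph)+o(n^d)$. For any equilibrium state $\nu$, it follows that
\begin{align*}
D(\nu|_n\|\mu_n)&=\log Z_n-H(\nu|_n)-\int\log W_n\,d\nu\\
&\le n^d\Big(P(\ph)-h(\nu)-\int\ph\,d\nu\Big)+o(n^d)=o(n^d).
\end{align*}
Theorem~\ref{thm:transport} gives $\dbar(\nu|_n,\mu_n)\to0$. By the triangle inequality and Lemma~\ref{lem:dbar}, there is only one equilibrium state $\mu$, which is therefore ergodic. The last assertion of Theorem~\ref{thm:main} follows by applying Theorem~\ref{thm:transport} to $\nu_n$ as well.

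\subsection{The Bernoulli property}
An ergodic process $\mu$ is \emph{finitely determined} if for every $\eps>0$ there are $L$ and $\eta>0$ with the following property. Let $\nu$ be an ergodic measure on the full shift, with $|h(\nu)-h(\mu)|<\eta$ and with $\nu|_L$ within $\eta$ of $\mu|_L$ in total variation. Then $\lim_n\dbar(\nu|_n,\mu|_n)\le\eps$. This limit exists for any two invariant measures. Finitely determined $\ZZ^d$ processes are Bernoulli \cite{OW}, so it is enough to verify this property.

Let $\delta$ be given by Theorem~\ref{thm:transport} for $\eps/3$. Since $\mu$ is an equilibrium state, we can fix $L$ such that
\begin{equation}\label{eq:L}
\log Z_L-\int\log W_L\,d\mu\le L^d\big(h(\mu)+\delta/2\big).
\end{equation}
Take $n=kL$, and divide $E_n$ into $k^d$ translates of $E_L$, which we call blocks. Let $\lambda$ be the product of copies of $\mu_L$ over the blocks. By (E1), $\lambda$ is an exchange weight.

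Let $\nu$ be as above. Sample a pattern from $\nu|_n$, and replace each block that is not in $\LLL_L$ by a fixed element of $\LLL_L$. Call the resulting law $\nu'$. Each block is changed with probability at most $\eta$, so $\dbar(\nu|_n,\nu')\le\eta$.

We write $o_\eta(1)$ for quantities that tend to zero with $\eta$, uniformly in $k$ and $\nu$. The original pattern can be recovered from the new one if we record, for each block, either that it was unchanged or what it contained. Each record has entropy $o_\eta(1)$. Hence
\[
H(\nu')\ge n^d\big(h(\mu)-o_\eta(1)\big).
\]
Each block marginal of $\nu'$ is supported on $\LLL_L$ and is within $2\eta$ of $\mu|_L$. Together with \eqref{eq:L}, this gives
\begin{align*}
D(\nu'\|\lambda)&\le k^d\Big(\log Z_L-\int\log W_L\,d\mu+o_\eta(1)\Big)-H(\nu')\\
&\le n^d\big(\delta/2+o_\eta(1)\big).
\end{align*}
For small $\eta$ the right-hand side is at most $\delta\,\#E_n$, and so $\dbar(\nu',\lambda)\le\eps/3$. The same argument with $\nu=\mu$ gives $\dbar(\mu|_n,\lambda)\le\eps/3$. If also $\eta\le\eps/3$, then $\dbar(\nu|_n,\mu|_n)\le\eps$ for every $k$. This completes the proof of Theorem~\ref{thm:main}. \qed

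\section{Proofs of the remaining technical results}\label{sec:other}

\subsection{Proof of Proposition~\ref{prop:factor}}
Let $Y$ be the additive factor of $X$ defined by $\pi$. The preimage under $\pi$ of $\Lambda_n\times S'$ is finite, so it lies in a translate of some $E_k$. We obtain $\LLL_n(Y)$ from the corresponding translate of $\LLL_k(X)$ in three steps. First delete the coordinates outside this preimage. Then sum the coordinates in each fibre of $\pi$. Finally, add a zero coordinate for each empty fibre. Each step preserves the exchange property, by (E3) and (E1). \qed

\subsection{Proof of Lemma~\ref{lem:rank}}
Let $A,B$ be subsets of the ground set and let $i\in A\setminus B$. If
\[
\rk(A-i)+\rk(B+i)\ge\rk A+\rk B,
\]
then $w=e_i$ satisfies Definition~\ref{def:ex}.

Otherwise $i$ is spanned by $B$ but not by $A-i$. Choose a circuit $C\subset B+i$ that contains $i$. Some $j\in C-i$ is not spanned by $A-i$, and in particular $j\in B\setminus A$. Then $\rk(A-i+j)=\rk A$. Since $j\in C$, we also have $\rk(B+i-j)=\rk(B+i)=\rk B$. So $w=e_i-e_j$ satisfies the definition. \qed

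\end{document}
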